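\documentclass[11pt]{amsart}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathcal U}
\newcommand{\RR}{\mathcal R}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Extension of smooth CR maps]{A short proof of the extension of smooth CR maps in any codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32H40, 32V25}


\begin{abstract}
We give a short proof of the Pinchuk--Sukhov extension theorem for smooth CR maps between real analytic strictly pseudoconvex hypersurfaces. The proof needs no bound on the codimension.
\end{abstract}

\maketitle

\section{Introduction}

It has long been conjectured that a smooth CR map from a real analytic strictly pseudoconvex hypersurface in $\C^n$, $n \geq 2$, to another one in $\C^N$ is the restriction of a holomorphic map. Forstneri\v c \cite{Fo} obtained the extension near a dense open set of points. Pinchuk and Sukhov \cite{PS} obtained it near every point when $N < 2n$. They start from Forstneri\v c's theorem and continue the graph as an analytic set, by means of Rothstein's theorem and repeated reflections in Segre varieties.

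We prove their theorem without these tools, and without the restriction on $N$.

\begin{theorem}
\label{main}
Let $2 \leq n \leq N$. Every $C^\infty$ CR map $f: M \to M'$ between real analytic strictly pseudoconvex hypersurfaces $M \subset \C^n$ and $M' \subset \C^N$ extends holomorphically to a neighborhood of $M$.
\end{theorem}

The new observation, made in section 3, is that $f$ equals the sum of its Taylor series at a point as soon as this series converges. The reason is Cauchy's theorem in a half-disc. The convergence itself is a theorem of Lamel and Mir \cite{LM} on formal CR maps. We do not assume it: sections 4 and 5 give a complete proof, which is a shortened form of their method for the case of hypersurfaces. Besides normal coordinates and elementary function theory, we use only Lewy's one-sided extension theorem and Artin's approximation theorem.

\section{Notations and preliminaries}

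A holomorphic germ at a point of $M$ is determined by its values on $M$, so local extensions of $f$ patch together. We therefore work near $0 \in M$, with $f(0) = 0$.

Choose normal coordinates $(z,w) \in \C^{n-1} \times \C$ for $M$ (see \cite[Chapter 4]{BER}). After a linear change, $M$ is given by
$$
\im w = \varphi(z,\bar z,\re w) = |z|^2 + O(3), \qquad \varphi(z,0,s) = \varphi(0,\bar z,s) = 0,
$$
with $\varphi$ real analytic. Solving for $w$ gives the equivalent equation $w = Q(z,\bar z,\bar w)$, where $Q$ is a convergent series with
\begin{equation}
\label{Q}
Q = \bar w + 2i|z|^2 + O(3), \qquad Q(z,0,\bar w) = Q(0,\bar z,\bar w) = \bar w .
\end{equation}

For a neighborhood $\U$ of $0$, let $\U^- = \U \cap \{\im w > \varphi\}$ be its pseudoconvex side. By Lewy's theorem (see \cite[Chapters 7, 8]{BER}), if $\U$ is small then $f$ extends holomorphically to $\U^-$ and the extension is $C^\infty$ up to $M$. Its Taylor series at $0$ is thus a formal holomorphic map $F \in \C[[z,w]]^N$.

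Let $\rho'(z',\bar z')$ be a real analytic strictly plurisubharmonic defining function of $M'$ near $0$. We regard it as a holomorphic function of its two arguments. The rows of its first derivatives in $z'$ and in $\bar z'$ are denoted by $\partial\rho'$ and $\bar\partial\rho'$, and $\rho'_{k\bar l} = \partial^2\rho'/\partial z'_k\partial\bar z'_l$. The following inequality is standard, and is also used in \cite{PS}.

\begin{lemma}
\label{sign}
There are a ball $\U'$ centered at $0 \in \C^N$ and $c > 0$ such that
$$
\re \rho'(p,\bar q) \leq -c\,|p-q|^2 \quad \text{for all } p,q \in M' \cap \U'.
$$
\end{lemma}

\begin{proof}
Put $e = p-q$. Then
\begin{align*}
-2\re\rho'(p,\bar q) &= \rho'(p,\bar p) - \rho'(p,\bar q) - \rho'(q,\bar p) + \rho'(q,\bar q) \\
&= \int_0^1\!\!\int_0^1 \sum_{k,l} \rho'_{k\bar l}(q+se,\bar q+s'\bar e)\, e_k\bar e_l \,ds\,ds' .
\end{align*}
If $\U'$ is small, the matrix under the integral is uniformly close to the positive definite matrix $(\rho'_{k\bar l}(0))$.
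\end{proof}

For two groups of variables $x$ and $t$, let $\C\{x\}[[t]]$ be the ring of formal series $\sum u_\beta(x)t^\beta$ in which each $u_\beta$ converges. No common radius is required. This ring is stable under differentiation. By the chain rule, it is also stable under substitution of its elements without constant term into convergent series. We use the same notation for vector-valued series. We write $\ord$ for the order of vanishing in all the variables and $\ord_t$ for the order in $t$ alone.

Artin's theorem \cite{Ar} states the following. \emph{Let $G(x,y)$ be a holomorphic map germ at $(0,y^0)$, and let $\hat y(x)$ be a formal solution of $G(x,y) = 0$ with $\hat y(0) = y^0$. Then for every $m$ there is a convergent solution $y(x)$ with $\ord(y-\hat y) > m$.} We need one consequence of it. Arguments of this kind go back to Mir \cite{Mi}.

\begin{lemma}
\label{artin}
Let $y = (y_1,\dots,y_N)$ and $\Phi = (\Phi_1,\dots,\Phi_N) \in \C\{x,y\}[[t]]$. Suppose that $u \in \C[[x,t]]^N$ satisfies $u(0) = 0$ and
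$$
\Phi(x,t,u) = 0, \qquad \det \Phi_y(x,t,u) \not\equiv 0 .
$$
Then $u \in \C\{x\}[[t]]$.
\end{lemma}

\begin{proof}
Let $m = \ord\det\Phi_y(x,t,u)$ and fix $k \geq m$. For $v = \sum_{|\beta| \leq k} v_\beta(x)t^\beta$ with $v(0) = 0$, the condition
\begin{equation}
\label{trunc}
\ord_t \Phi(x,t,v) > k
\end{equation}
is a finite system of equations, holomorphic in $(x,v_0)$ and polynomial in the other $v_\beta$. The coefficients $u_\beta$ of $u$ solve it formally. By Artin's theorem, (\ref{trunc}) has a convergent solution $v$ with $\ord(v-u) > m$. Write
$$
\Phi(x,t,v) = A\,(v-u), \qquad A = \int_0^1 \Phi_y\bigl(x,t,u+s(v-u)\bigr)\,ds .
$$
The matrices $A$ and $\Phi_y(x,t,u)$ agree up to degree $m$, so $\ord_t\det A \leq \ord\det A = m$. Cramer's rule and (\ref{trunc}) now give $\ord_t(v-u) > k-m$. Thus $u_\beta = v_\beta$ converges for $|\beta| \leq k-m$, and $k$ is arbitrary.
\end{proof}

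\section{Boundary behaviour of $f$}

We begin with a form of the local Hopf lemma of Huang, Krantz, Ma and Pan \cite{HKMP} and of Baouendi and Rothschild \cite{BR}. Let $D = \{\lambda \in \C : |\lambda| < \varepsilon,\ \im\lambda > 0\}$.

\begin{lemma}
\label{hopf}
Let $h$ be holomorphic in $D$ and continuous on $\overline D$, with $h(\lambda) = O(|\lambda|^k)$ for every $k$. If $\re h \leq 0$ on $[-\varepsilon,\varepsilon]$, then $\re h = 0$ there.
\end{lemma}

\begin{proof}
The function $h(\lambda)(\varepsilon/\lambda)^{2k}$ is continuous on $\overline D$, so its integral over $\partial D$ vanishes by Cauchy's theorem. Since $|\varepsilon/\lambda| = 1$ on the semicircle, taking real parts gives
$$
\int_{-\varepsilon}^{\varepsilon} |\re h(\lambda)|\,(\varepsilon/\lambda)^{2k}\,d\lambda \leq \pi\varepsilon \max_{\overline D}|h| .
$$
Let $k \to \infty$.
\end{proof}

We apply this to a function which compares $f$ with the reflection of its Taylor series. Reflection in transversal complex curves is the classical device of Lewy and Pinchuk, and the use of a Hopf lemma to identify two maps with high contact is familiar from Burns and Krantz \cite{BK}.

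\begin{proposition}
\label{unique}
If $F$ converges, then its sum is a holomorphic extension of $f$ near $0$.
\end{proposition}

\begin{proof}
Let $g$ be the sum of $F$. The restriction of $\rho'(g,\bar g)$ to $M$ is real analytic and has the same Taylor series as $\rho'(f,\bar f) = 0$. Hence $g$ maps $M$ to $M'$ near $0$. Shrink $\U$ so that this holds in $\U$, the set $\U^-$ is connected, and $f$ and $g$ take their values in $\U'$.

For $b \in \C^{n-1}$ with $|b| \leq 1$, consider the complex curve
$$
\gamma(\lambda) = \bigl(b\lambda,\ \lambda + i\varphi(b\lambda,\bar b\lambda,\lambda)\bigr).
$$
It sends real $\lambda$ to $M$. Along it we therefore have $\im w - \varphi = (1+O(|\lambda|))\im\lambda$, uniformly in $b$. So there is $\varepsilon > 0$, independent of $b$, such that $\gamma$ maps $\{|\lambda| \leq \varepsilon\}$ to $\U$ and $D$ to $\U^-$. Set
$$
h(\lambda) = \rho'\Bigl(f(\gamma(\lambda)),\ \overline{g(\gamma(\bar\lambda))}\Bigr).
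$$
This function is holomorphic in $D$ and continuous on $\overline D$. If we replace $f$ by $g$ in this formula, we get a holomorphic function which vanishes for real $\lambda$, and hence identically. Consequently
$$
|h(\lambda)| \leq C\,|f(\gamma(\lambda)) - g(\gamma(\lambda))| = O(|\lambda|^k) \quad \text{for every } k .
$$
For real $\lambda$, lemma \ref{sign} gives
$$
\re h(\lambda) \leq -c\,|f(\gamma(\lambda)) - g(\gamma(\lambda))|^2 .
$$
By lemma \ref{hopf}, $f = g$ on $\gamma([-\varepsilon,\varepsilon])$. As $b$ varies, these arcs cover the open subset $\{|z| < \re w < \varepsilon\}$ of $M$. By the boundary uniqueness theorem, $f = g$ on $\U^-$, and so on $M \cap \U$.
\end{proof}

\section{Reflection of formal maps}

In this section we find $N$ equations for $F$ to which lemma \ref{artin} can be applied. Differentiating the identity $\rho'(F,\bar F) = 0$ along CR vector fields may give fewer than $N$ independent equations. The missing ones come from the conjugates of the vectors $V_j$ below, which are infinitesimal deformations of $F$ as in \cite{LM}. Earlier forms of this idea appear in \cite{Hu,La}.

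Let $\RR$ be the ring of formal series with complex coefficients in the real coordinates $\re z$, $\im z$, $\re w$ of $M$. By convergent changes of variables,
$$
\RR = \C[[z,\bar z,w]] = \C[[z,\bar z,\bar w]], \qquad w = Q(z,\bar z,\bar w), \quad \bar w = \bar Q(\bar z,z,w).
$$
Complex conjugation acts on $\RR$ and interchanges the subrings $\C[[z,w]]$ and $\C[[\bar z,\bar w]]$. In the variables $(z,\bar z,w)$, the CR vector fields of $M$ are $L_j = \partial/\partial\bar z_j$. They annihilate $\C[[z,w]]$, and in the variables $(z,\bar z,\bar w)$ they have convergent coefficients. Since $f(M) \subset M'$, we have $\rho'(F,\bar F) = 0$ in $\RR$.

Expand
\begin{equation}
\label{rows}
\partial\rho'(F,\bar F) = \sum_\alpha a_\alpha(z,w)\,\bar z^\alpha .
\end{equation}
Let $d$ be the rank of the family of rows $a_\alpha$ over the fraction field of $\C[[z,w]]$, and choose independent rows $a_{\alpha_1},\dots,a_{\alpha_d}$. Cramer's rule gives $N-d$ independent columns $V_j \in \C[[z,w]]^N$ such that $a_\alpha V_j = 0$ for all $\alpha$, and \emph{the entries of the $V_j$ are polynomials in the entries of the $a_{\alpha_i}$}. (If $d = N$ there are no $V_j$.) By (\ref{rows}),
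\begin{equation}
\label{V}
\partial\rho'(F,\bar F)\,V_j = 0 .
\end{equation}
With $y = (y_1,\dots,y_N)$ as new variables, define $\Phi \in \RR[[y]]^N$ by
\begin{equation}
\label{Phi}
\begin{aligned}
\Phi_i(y) &= L^{\alpha_i}\bigl[\rho'(y,\bar F)\bigr], && 1 \leq i \leq d, \\
\Phi_{d+j}(y) &= \bar\partial\rho'(y,\bar F)\,\bar V_j, && 1 \leq j \leq N-d .
\end{aligned}
\end{equation}

\begin{lemma}
\label{system}
In $\RR$ we have $\Phi(F) = 0$ and $\det\Phi_y(F) \not\equiv 0$.
\end{lemma}

\begin{proof}
Since $L_jF = 0$, the substitution $y = F$ commutes with $L^\alpha$. Hence the first $d$ components of $\Phi(F)$ vanish. The others vanish by the conjugate of (\ref{V}).

Suppose that $\Phi_y(F)W = 0$ for some nonzero $W \in \RR^N$. The first $d$ rows of $\Phi_y(F)$ are $L^{\alpha_i}[\partial\rho'(F,\bar F)]$. They are independent, because at $\bar z = 0$ they reduce to $\alpha_i!\,a_{\alpha_i}$. They annihilate the $V_j$, as one sees by applying $L^{\alpha_i}$ to (\ref{V}). So the $V_j$ span the kernel of these rows over the fraction field of $\RR$. Clearing denominators, we may assume that $W = \sum c_jV_j$ with $c_j \in \RR$.

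With superscripts denoting components, the last $N-d$ rows give
$$
\sum_{k,l} \rho'_{k\bar l}(F,\bar F)\,W^k\,\overline{V_j^l} = 0 .
$$
Multiplying by $\bar c_j$ and summing over $j$, we get $\sum \rho'_{k\bar l}(F,\bar F)W^k\overline{W^l} = 0$. Let $P \not\equiv 0$ be the homogeneous part of lowest degree of $W$ in the real coordinates of $M$. Then $\sum \rho'_{k\bar l}(0)P^k\overline{P^l} \equiv 0$. This is impossible, since $(\rho'_{k\bar l}(0))$ is positive definite.
\end{proof}

\section{Proof of Theorem}

By proposition \ref{unique}, it remains to show that $F$ converges. We follow the Segre set method of Baouendi, Ebenfelt and Rothschild \cite{BER2}, which here takes only two steps.

In the variables $(z,\bar z,\bar w)$, the element $F$ of $\RR^N$ is the series
$$
u = F(z,Q(z,\bar z,\bar w)).
$$
Split these variables into two groups $x$ and $t$. If $\bar F$ and all the $\bar V_j$ belong to $\C\{x\}[[t]]$, then $\Phi \in \C\{x,y\}[[t]]$ by (\ref{Phi}). Lemmas \ref{system} and \ref{artin} therefore give the implication
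\begin{equation}
\label{step}
\bar F,\ \bar V_1,\dots,\bar V_{N-d} \in \C\{x\}[[t]] \quad \Longrightarrow \quad u \in \C\{x\}[[t]] .
\end{equation}

\subsection{The first Segre set}
Take $x = z$ and $t = (\bar z,\bar w)$. The hypothesis of (\ref{step}) holds because $\bar F$ and $\bar V_j$ do not depend on $z$. So $u \in \C\{z\}[[\bar z,\bar w]]$. Setting $\bar z = 0$ and using (\ref{Q}), we obtain $F \in \C\{z\}[[w]]$.

The same is true of the $V_j$. Indeed, in the variables $(z,\bar z,w)$ the element $\bar F$ is the series $\bar F(\bar z,\bar Q(\bar z,z,w))$. Both of its arguments vanish when $(\bar z,w) = 0$, so the coefficient of each $\bar z^\alpha w^k$ involves only finitely many terms of $\bar F$ and converges in $z$. Thus $F$ and $\bar F$ belong to $\C\{z\}[[\bar z,w]]$, and hence so does $\partial\rho'(F,\bar F)$. By (\ref{rows}), all the $a_\alpha$ belong to $\C\{z\}[[w]]$, and therefore $V_j \in \C\{z\}[[w]]$.

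\subsection{The second Segre set}
Conjugating, we find that $\bar F, \bar V_j \in \C\{\bar z\}[[\bar w]]$. So (\ref{step}) applies with $x = (z,\bar z)$ and $t = \bar w$. Set $\bar w = 0$ and write $\chi$ for the independent variable $\bar z$. We conclude that $F(z,Q(z,\chi,0))$ converges.

By (\ref{Q}), we can write $Q(z,\chi,0) = \sum z_j\psi_j(z,\chi)$, where $\psi = 2i\chi + O(2)$ is holomorphic. The implicit function theorem solves $\psi(z,\chi) = (s,0,\dots,0)$ by a holomorphic germ $\chi = \chi(z,s)$ vanishing at $0$. Here we use $n \geq 2$. Substituting this germ, we see that $F(z,z_1s)$ converges.

Finally, write $F = \sum c_{\alpha k}z^\alpha w^k$. Then $c_{\alpha k}$ is the coefficient of $z^\alpha z_1^ks^k$ in $F(z,z_1s)$, so $|c_{\alpha k}| \leq C^{1+|\alpha|+2k}$ for some constant $C$. Hence $F$ converges, and Theorem \ref{main} is proved. \qed

\end{document}
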